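# Two-Way Channels and Multiple Access Channels with Feedback Have Uncomputable Capacities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two terminals that share a discrete memoryless channel and both observe its output. If each terminal decodes the message of the other, this is Shannon's two-way channel. If a third party decodes both messages, it is the multiple access channel with feedback. A computable description of the capacity region has long been sought for both models. In this paper we prove that none exists. No algorithm approximates either sum capacity to within any fixed number of bits, even when the output is a deterministic function of the two inputs. Furthermore, no computable sequence of outer bounds converges to capacity. The proof regards each terminal as both a helper and a wire-tapper of the other. We construct channels on which the largest conceivable rate forces each terminal to help with symbols that remain confidential to it. We then show that any code which does so contains a near-perfect solution of a given subgroup test.

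## I. Introduction

The two-way channel was introduced by Shannon [1] in 1961. He gave an inner bound, an outer bound and a limiting expression for its capacity region. Dueck [2] showed that the inner bound is not tight, and Schalkwijk [3] showed this for the binary multiplying channel, which is deterministic and has a single common output. Han [4] gave a general adaptive coding scheme. The outer bound was improved by Zhang, Berger and Schalkwijk [5] and, for channels with a common output, by Hekstra and Willems [6].

The multiple access channel with feedback has a parallel history. Gaarder and Wolf [7] found that feedback can enlarge the capacity region. Cover and Leung [8] gave an inner bound, which Willems [9] proved tight for a class of channels. Ozarow [10] solved the two-user Gaussian case. Kramer [11] described the capacity regions of both models by limits of directed informations. These limits approach capacity from below, with no estimate of the remaining error. It has remained open whether either region has a single-letter description, or can be computed at all.

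Negative results are known in other settings. Capacity is uncomputable for channels with memory [12]. Solvability of network coding problems [13] and membership in the closed entropy cone [14] are undecidable when the number of nodes or variables is part of the input. Recently, Marton's inner bound for the broadcast channel was shown to be suboptimal [15]. We know of no earlier uncomputability result for the two models considered here.

A related model is the relay channel with confidential messages of Oohama [16]. There a single node is both a helper and a wire-tapper, and codes are analyzed through its equivocation. A similar double role arises in our problems, which have no secrecy requirement. In a two-way channel, whatever a terminal knows in advance about the next output is lost rate. At the largest conceivable rate, each symbol must therefore be confidential to its recipient until it is delivered. We design the channel so that delivery also needs the recipient's help. By comparing the equivocations of a family of wire-tappers, we show that there is essentially one way to help without knowing: the terminals must present again a pair of symbols produced in an earlier channel use.

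The order of these presentations defines permutations, and the channel tests the fixed points of words in them. Bowen, Chapman, Lubotzky and Vidick [17], [18], building on [19], proved that such tests encode the halting problem. Their theorem is the only deep result that we use without proof.

Several of our tools have earlier sources. Fictitious observers appear in the converses of [6] and [20]. Sparse bipartite graphs were used to obtain correlation without common information by Muchnik [21]. The Fourier argument in Appendix D is the standard analysis of linearity and dictatorship tests [22], [23].

## II. Two-Way Channels and Multiple Access Channels with Feedback

A *channel* in this paper is a map $\phi:\mathcal X_1\times\mathcal X_2\to\mathcal Y$ between finite sets, given by its table. Our negative results for this class carry over to general discrete memoryless channels. Logarithms are to base 2.

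Terminal $i\in\{1,2\}$ has a message $M_i$, uniform on a set of size $\lceil 2^{nR_i}\rceil$. The two messages are independent. At time $t=1,\dots,n$, terminal $i$ sends a function $X_{i,t}$ of $(M_i,Y^{t-1})$, and both terminals observe $Y_t=\phi(X_{1,t},X_{2,t})$. We consider two decoding requirements.

* In the *two-way channel*, terminal $i$ estimates the other message from $(M_i,Y^n)$.
* In the *multiple access channel with feedback*, a receiver estimates both messages from $Y^n$.

A pair $(R_1,R_2)$ is achievable if the average error probability can be made to vanish as $n\to\infty$. The suprema of $R_1+R_2$ over achievable pairs are denoted by $C_{\rm tw}(\phi)$ and $C_{\rm fb}(\phi)$, respectively. By Fano's inequality,

$$C_{\rm tw}(\phi)\le 2\log|\mathcal Y|,\qquad C_{\rm fb}(\phi)\le\log|\mathcal Y|. \tag{1}$$

## III. Main Results

The results of this section are proved in Section V.

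### A. Uncomputability of the Sum Capacities

Let $C$ stand for either $C_{\rm tw}$ or $C_{\rm fb}$.

**Theorem 1.** *The set of pairs $(\phi,r)$, where $r$ is an integer and $C(\phi)<r$, is not recursively enumerable.*

**Corollary 1.** *For every constant $\Delta>0$, there is no algorithm that, given $\phi$, outputs a rational number within $\Delta$ of $C(\phi)$.*

**Corollary 2.** *Let $C_1,C_2,\dots$ be upper bounds on $C$ such that $C_j(\phi)$ can be computed to any precision from $(j,\phi)$. Then $\inf_jC_j(\phi)>C(\phi)$ for some $\phi$.*

A capacity formula of the usual kind optimizes mutual informations over distributions with a prescribed factorization. If the number of letters and the auxiliary alphabets have computable bounds, a grid search evaluates it. By Corollary 1, neither model has such a formula. Our results do not exclude expressions with unbounded auxiliary alphabets. They also say nothing about any particular small channel, such as the binary multiplying channel.

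### B. Reduction from Subgroup Tests

A *test* is a triple $T=(\mathcal G,\Omega,\mathcal D)$. Here $\mathcal G$ is a finite set of generators, $\Omega$ is a finite set of nonempty words in the letters $s^{\pm1}$, $s\in\mathcal G$, and $\mathcal D$ is a family of subsets of $\Omega$.

An *action* assigns to each generator a permutation of a nonempty finite set. We write $zw$ for the point reached from $z$ by applying the letters of $w$ from left to right. The point $z$ *passes* if $\{w\in\Omega:zw=z\}\in\mathcal D$. An action is *perfect* if every point passes. Let $\mathrm{val}(T)$ be the supremum, over all actions, of the fraction of points that pass.

**Theorem 2** (Bowen, Chapman, Lubotzky and Vidick [17], [18])**.** *There is an algorithm that converts a Turing machine into a test $T$ with the following properties. If the machine halts, then $T$ has a perfect action. If it does not halt, then $\mathrm{val}(T)<1$.*

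In [17], a subgroup test is a finite probability distribution on conditions of this form, and the supremum is called its sofic value. Taking the conjunction of the conditions of positive probability preserves both conclusions and gives the statement above.

Let $\mathcal D$ be nonempty. In Section IV we construct two channels $\phi,\bar\phi$ and an integer $\rho$ from $T$, a positive integer $b$ and a finite table $\sigma$. They satisfy $C_{\rm tw}(\phi)\le2\rho$ and $C_{\rm fb}(\bar\phi)\le2\rho$.

**Theorem 3.**

*(a) If $T$ has a perfect action, then $C_{\rm tw}(\phi)=C_{\rm fb}(\bar\phi)=2\rho$ for every $b$ and $\sigma$.*

*(b) If $\mathrm{val}(T)<1$, then for every sufficiently large $b$ there is a $\sigma$ such that $C_{\rm tw}(\phi)<2\rho$ and $C_{\rm fb}(\bar\phi)<2\rho$.*

## IV. Channels Associated with a Test

Define the set of *ports* and the set of *label positions* by

$$\mathcal P=\{0\}\cup(\mathcal G\times\{-1,+1\}),\qquad \mathcal I=\{(w,r,q):w\in\Omega,\ r\in\{1,2\},\ 0\le q\le|w|\}.$$

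Set $k=|\mathcal P|$, $m=|\mathcal I|$, $d=2^b$ and $\rho=2kb+m$. Sums of bits and bit vectors are taken over $\mathbb F_2$.

A *header* is a triple $\theta=(\kappa,\ell,p)$ consisting of a port $\kappa$, a *label* $\ell\in\mathbb F_2^{\mathcal I}$ and a *payload* $p\in\mathbb F_2^b$. A *vertex* is a pair $(\theta,a)$ with $a\in\mathbb F_2^b$. The set $\mathcal V$ of vertices has size $k2^md^2$.

The table $\sigma$ specifies a permutation $\sigma_{\theta,\theta'}$ of $\mathbb F_2^b$ for each ordered pair of headers. An ordered pair of vertices $((\theta,a),(\theta',a'))$ is an *edge* if $a'=\sigma_{\theta,\theta'}(a)$. This defines a bipartite graph on two copies of $\mathcal V$, regular of degree $k2^md$.

Each use of $\phi$ performs the following three operations in parallel.

**1) Issuing.** Terminal $i$ inputs one label $\ell_i$ and, for each port $\kappa$, two strings $p_{i\kappa},a_{i\kappa}\in\mathbb F_2^b$. These are $\rho$ bits in total. With $\theta_{i\kappa}=(\kappa,\ell_i,p_{i\kappa})$, the channel outputs the *receipts*

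$$c_\kappa=\sigma_{\theta_{1\kappa},\theta_{2\kappa}}(a_{1\kappa})+a_{2\kappa},\qquad\kappa\in\mathcal P. \tag{2}$$

The vertices $A=(\theta_{1\kappa},a_{1\kappa})$ and $B=(\theta_{2\kappa},c_\kappa+a_{2\kappa})$ form an edge, called the *ticket* issued at port $\kappa$. After this channel use, terminal 1 knows $A$ and terminal 2 knows $B$.

**2) Presenting.** For each port $\kappa$, terminal 1 inputs a vertex $\alpha_\kappa$ and terminal 2 inputs a vertex $\beta_\kappa$, both with port $\kappa$ in their headers. Let $\lambda_\kappa$ be the sum of their labels.

Terminal 1 also inputs a *control*. It consists of modes $\mu_w\in\{0,1,2\}$ satisfying $\{w:\mu_w=0\}\in\mathcal D$, and bits $\gamma_{w,r}$.

Port $\kappa$ is *accepted* if $(\alpha_\kappa,\beta_\kappa)$ is an edge and, in the case $\kappa=0$, the following *checks* also hold:

$$\lambda_0(w,r,0)+\lambda_0(w,r,|w|)=\gamma_{w,r}\quad\text{whenever }\mu_w=0,\ r\in\{1,2\}. \tag{3}$$

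The *port output* is the sum of the two presented payloads if the port is accepted, and zero otherwise.

**3) Label output.** The channel outputs a vector $\Lambda\in\mathbb F_2^{\mathcal I}$. If $q\ge1$ and the $q$th letter of $w$ is $s^\epsilon$, then

$$\Lambda(w,r,q)=\lambda_{(s,-\epsilon)}(w,r,q-1)+\lambda_{(s,\epsilon)}(w,r,q). \tag{4}$$

The remaining bits are

$$\Lambda(w,r,0)=\lambda_0(w,r,|w|)+\mathbf 1\{\mu_w=r\}\,\lambda_0(w,r,0). \tag{5}$$

The output $Y$ of $\phi$ consists of the receipts, the port outputs and $\Lambda$. It has $\rho$ bits and depends only on the current inputs.

The channel $\bar\phi$ is $\phi$ together with one more link. Terminal $i$ inputs $U_i\in\mathbb F_2^\rho$, and the additional output $Y'$ is $U_1$ if $U_1=U_2$ and zero otherwise. The bounds $C_{\rm tw}(\phi)\le2\rho$ and $C_{\rm fb}(\bar\phi)\le2\rho$ follow from (1).

## V. Proofs of the Theorems

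We prove the two parts of Theorem 3 in the first two subsections, and Theorem 1 in the third.

### A. Direct Part

*Proof of Theorem 3(a):* Take a perfect action on $\{1,\dots,u\}$. For each point $z$ and word $w$, set $\mu_w(z)=0$ if $zw=z$. On each longer cycle of $w$, assign the modes 1 and 2 so that both occur. These modes are admissible because every point passes.

We use $E+3$ blocks of length $u$ and identify the positions in a block with the points. For $e=1,\dots,E$, the $e$th portion of the messages is sent as follows.

* In block $e$, at position $z$, each terminal uses $\rho$ new message bits as its issuing input. Let $\lambda^z$ be the sum of the two labels.
* In block $e+1$, at position $z$, the terminals present at port $(s,-1)$ the ticket issued for that port at position $z$ of block $e$. At port $(s,+1)$ they present the ticket issued for that port at position $zs$ of block $e$.
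* In block $e+2$, at position $z$, they present at port 0 the ticket issued for that port at position $z$ of block $e$. Terminal 1 uses the modes $\mu_w(z)$.

An idle port receives a fixed edge with zero labels. When port 0 is idle, terminal 1 uses any admissible modes and $\gamma=0$.

Write $w_q$ for the prefix of $w$ of length $q$. By (4), block $e+1$ reveals the sum of any two consecutive terms of each sequence

$$\lambda^{z}(w,r,0),\ \lambda^{zw_1}(w,r,1),\ \dots,\ \lambda^{zw}(w,r,|w|). \tag{6}$$

If $zw=z$, terminal 1 therefore knows the left side of (3) and inputs it as $\gamma_{w,r}$. Thus all ports are accepted and all payload sums are output.

Every label bit lies in exactly one sequence (6), so the labels are determined once the last terms $\lambda^z(w,r,|w|)$ are known. If $\mu_w(z)\ne r$, then (5) gives this term directly. If $\mu_w(z)=r$, then (5) and (6) express it through $\lambda^{zw}(w,r,|w|)$. Following the cycle of $w$, we reach a point whose mode is not $r$. Hence the outputs determine every $\lambda^z$.

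Each terminal now knows the headers of the other, and it recovers the remaining message bits from (2). On $\bar\phi$, both terminals send the $e$th portion of $M_1$ over the additional link in block $e+3$. The receiver then decodes the $e$th portion of $M_2$ as terminal 1 did.

In both models each rate is $\rho E/(E+3)$ and no error occurs. Letting $E\to\infty$ completes the proof. ∎

### B. Converse Part

We first choose the table. Call $\sigma$ *generic* if it has the following two properties.

* **(G1)** For all $\mathcal A,\mathcal B\subseteq\mathcal V$, the number of edges in $\mathcal A\times\mathcal B$ is at most $b^2\max\{|\mathcal A|,|\mathcal B|,|\mathcal A||\mathcal B|/d\}$.
* **(G2)** For all maps $f,g:\mathcal V\to\mathcal V$, at most $3b^2d^2$ edges can be written as $(f(A),g(B))$ with $(A,B)$ an edge different from $(f(A),g(B))$.

**Lemma 1.** *A generic table exists for every sufficiently large $b$.*

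The proof is in Appendix A.

To treat both models together, we allow public announcements. A *protocol* for $\phi$ starts from independent finite random variables $M_1,M_2$. At time $t\le n$, terminal $i$ chooses its input and a finite-valued announcement $U_{i,t}$ as functions of

$$K_{i,t}=(M_i,Y^{t-1},U_1^{t-1},U_2^{t-1}).$$

The protocol is *efficient* if

$$H(M_1M_2)\le n(2\rho+1),\qquad \sum_{t=1}^nH(Y_t|K_{i,t})\ge n\Big(\rho-\frac1b\Big),\quad i=1,2. \tag{7}$$

**Lemma 2.** *Let $b$ be sufficiently large. If $C_{\rm tw}(\phi)=2\rho$ or $C_{\rm fb}(\bar\phi)=2\rho$, then $\phi$ has an efficient protocol.*

The proof is in Appendix B.

From now on, suppose that we are given a generic table and an efficient protocol for each of infinitely many $b$. By Lemmas 1 and 2, it suffices to prove $\mathrm{val}(T)=1$. All limits are taken as $b\to\infty$ with $T$ fixed. The length $n$ may depend on $b$ in any way. We write "w.h.p." for "with probability tending to one."

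We often use the following consequence of the chain rule. If $(Q_j,Z_j)$ is a function of $Q_{j+1}$ for each $j$, then every random variable $N$ satisfies

$$\sum_jI(Z_j;N|Q_j)\le H(N). \tag{8}$$

Set $\mathcal J=\{1,\dots,n\}\times\mathcal P$, ordered by time and then by port, and let $L=kn$. This set indexes both the presented pairs and the tickets $(A_j,B_j)$ with their receipts $c_j$. For $S\subseteq\mathcal J$, write $\|S\|=|S|/L$. Let $\tau$ be uniform on $\mathcal J$ and independent of the messages, and let $\zeta=(\alpha,\beta)$ be the pair presented at $\tau$.

For $S,S'\subseteq\mathcal J$ we introduce a wire-tapper. At each time it adds the following entries to its record, in this order:

1. the control;
2. the presented pairs, one at a time;
3. for each ticket $j$ issued at that time, an entry consisting of $c_j$, of $A_j$ if $j\in S$, and of $B_j$ if $j\in S'$;
4. the announcements.

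Let $W_{S,S'}$ consist of $\tau$ and the part of this record that precedes $\zeta$. Let $W_S^*$ be obtained from $W_{S,\emptyset}$ by replacing the second vertex of each presented pair by the corresponding port output. Thus $W_S^*$ contains only data available to terminal 1.

We measure equivocation pointwise, in units of $b$ bits:

$$\imath(X|W)=-\frac1b\log P_{X|W}(X|W).$$

We write $\xi\lesssim\xi'$ if $\Pr\{\xi>\xi'+\varepsilon\}\to0$ for every $\varepsilon>0$, and $\xi\simeq\xi'$ if this holds in both directions. Such a relation holds *on an event* if the exceptional probabilities tend to zero after intersection with that event. Define

$$F(S)=\mathbf 1\{\imath(\alpha|W_S^*)<1\},\qquad G(S)=\mathbf 1\{\imath(\beta|W_{\emptyset,S})<1\}.$$

The next two lemmas are the core of the converse.

**Lemma 3.** *The pair $\zeta$ is accepted w.h.p. For every choice of sets $S$, which may depend on $b$, the following hold.*

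*(a) $\imath(\beta|M_1W_{\emptyset,\emptyset})\simeq\imath(\alpha|M_2W_{\emptyset,\emptyset})\simeq1$.*

*(b) $\imath(\alpha|W_{S,\emptyset})\simeq2-2F(S)$, $\ \imath(\beta|W_{\emptyset,S})\simeq2-2G(S)$, and $\mathbf EF(S)=\|S\|+o(1)$.*

*(c) $F(S)=G(S)=1-F(S^c)$ w.h.p.*

*(d) $\imath(\beta|\alpha W_{\mathcal J,S})\simeq\imath(\alpha|\beta W_{S,\mathcal J})\simeq1-F(S)$.*

**Lemma 4.** *Let $Q_t$ consist of $K_{1,t}$ and the port outputs at time $t$. For each $j=(t,\kappa)$ there is an index $J_j\in\mathcal J$, which is a function of $Q_t$, with the following property. Call $j$ regular if the pair presented at $j$ is accepted and equals the ticket $(A_{J_j},B_{J_j})$. Then w.h.p. $\tau$ is regular and no regular $j<\tau$ has $J_j=J_\tau$.*

These lemmas are proved in Appendices C and D.

*Proof of Theorem 3(b):* Call a time *good* if all its $k$ presentations satisfy the conclusion of Lemma 4. The expected number of bad times is $o(n)$. Hence the set $\Xi$ of good times has $H(\Xi)=o(n)$.

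Every header contains its port. So at a good time $t$ we have $J_{(t,\kappa)}=(\pi_\kappa(t),\kappa)$ for some time $\pi_\kappa(t)$, and each $\pi_\kappa$ is injective on $\Xi$.

Let $\lambda^z$ be the sum of the two issuing labels at time $z$. At a good time, $\lambda_\kappa=\lambda^{\pi_\kappa(t)}$. The left sides of the checks (3) and the outputs (4), (5) are then linear forms in the $nm$ bits of $(\lambda^1,\dots,\lambda^n)$. The coefficients of these forms are determined by $(Q_t,\Xi)$.

List the forms of all good times in chronological order, with the checks of each time before its outputs. Call a form *new* if it is outside the span of the preceding forms. Let $D$ be the number of output forms that are not new, and let $D'$ be the number of checks that are new.

The variable $Q_t$ determines all earlier outputs and the values of all checks at good times up to and including $t$. An output that is not new therefore contributes no conditional entropy. Together with (7) and (8), this gives

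$$nm-\mathbf ED\ \ge\ \sum_tH(\Lambda_t|Q_t\Xi)\ \ge\ n\Big(m-\frac1b\Big)-H(\Xi).$$

Thus $\mathbf ED=o(n)$. At most $nm$ forms are new, so $D'\le D+m(n-|\Xi|)$. We fix an outcome for which $D$, $D'$ and $n-|\Xi|$ are all $o(n)$.

For each generator $s$, extend the partial injection $\pi_{(s,-1)}(t)\mapsto\pi_{(s,+1)}(t)$, $t\in\Xi$, to a permutation of $\{1,\dots,n\}$. This defines an action. All but $o(n)$ points $z$ have the following two properties:

* $z=\pi_0(t)$ for a good time $t$;
* the walk from $z$ along each $w\in\Omega$ uses only steps of the partial injections or their inverses.

Consider such a point, and let $\mu$ be the modes at its time $t$. Since $\{w:\mu_w=0\}\in\mathcal D$, the point passes unless some $w$ is *wrong* at $z$, meaning that exactly one of $\mu_w=0$ and $zw=z$ holds.

To count wrong pairs $(z,w)$, draw a graph whose nodes are the $nm$ variables and one ground node. A form with two variables joins them, and a form with one variable joins it to the ground. A form is new exactly when its endpoints are not connected by preceding forms.

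The variables in (6) form a path, whose links are forms (4). By injectivity of the maps $\pi_\kappa$, no other form (4) meets this path. Forms (3) and (5) can meet its first node only at time $t$, and its last node only at a good time $t'$ with $\pi_0(t')=zw$. They meet no other node of the path.

*Case 1: $zw=z$ and $\mu_w=r\ne0$.* The path and the output (5) form a cycle, so one of these outputs is not new. Different pairs $(z,w)$ give disjoint cycles. This case occurs at most $D$ times.

*Case 2: $zw\ne z$ and $\mu_w=0$.* If $t'$ exists and $t'<t$, choose $r\in\{1,2\}$ different from the mode of $w$ at time $t'$. By (5), the last node of the path is then already joined to the ground. Otherwise choose $r=1$.

In either situation, just before the check $(w,r)$ of time $t$, the component of $\lambda^z(w,r,0)$ either lies inside the path or contains the ground. If it lies inside the path, the check is new, because $\lambda^z(w,r,|w|)$ is not on the path. If it contains the ground, then after the check the output (5) is not new. This case occurs at most $D+D'$ times.

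Hence all but $o(n)$ points pass, and $\mathrm{val}(T)=1$. ∎

### C. Proofs of Theorem 1 and Its Corollaries

*Proof of Theorem 1:* Suppose that the set is recursively enumerable. Given a Turing machine, compute the test of Theorem 2. If $\mathcal D$ is empty, the machine does not halt. Otherwise run through all $(b,\sigma)$ in parallel with the enumeration, and stop when $(\phi,2\rho)$ appears. For $C_{\rm fb}$, use $\bar\phi$ in place of $\phi$.

By Theorem 3, this search stops if and only if the machine does not halt. The set of non-halting machines would thus be recursively enumerable, which is false. ∎

*Proof of Corollary 1:* Let $\phi^q$ consist of $q$ parallel copies of $\phi$. A code for $\phi^q$ can be run on $\phi$ with $q$ times as many uses, and $q$ copies of a code for $\phi$ can be run on $\phi^q$. So $C(\phi^q)=qC(\phi)$. An algorithm with error $\Delta$ would give error $\Delta/q$ for every $q$, and would therefore enumerate the set in Theorem 1. ∎

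*Proof of Corollary 2:* If $\inf_jC_j=C$, then $C(\phi)<r$ holds exactly when $C_j(\phi)<r$ for some $j$. This condition is recursively enumerable, contrary to Theorem 1. ∎

## Appendix

### A. Proof of Lemma 1

Choose the permutations independently and uniformly. For $h\le d$ we have $d(d-1)\cdots(d-h+1)\ge(d!)^{h/d}\ge(d/3)^h$. It follows that, for any $h$, any $h$ distinct pairs of vertices are all edges with probability at most $(3/d)^h$. We also use $\binom{x}{h}\le(3x/h)^h$.

For (G1), fix sizes $x,y\ge1$ and set $h=\lceil b^2\max\{x,y,xy/d\}\rceil$. For $b\ge5$, the probability that some sets of these sizes span $h$ edges is at most

$$|\mathcal V|^{x+y}\Big(\frac{9xy}{hd}\Big)^h\le|\mathcal V|^{x+y}2^{-h}\le\big(|\mathcal V|\,2^{-b^2/2}\big)^{x+y}.$$

Since $|\mathcal V|=2^{O(b)}$, the sum over $x,y$ tends to zero.

For (G2), set $h=b^2d^2$ and suppose that $f,g$ violate the bound. Choose one preimage edge for each of $3h$ image edges. These preimages are distinct, so each edge belongs to at most two of the resulting couples (preimage, image). A greedy choice gives $h$ couples whose $2h$ edges are all distinct. For fixed $f,g$, the probability that such couples exist is at most

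$$\binom{|\mathcal V|^2}{h}\Big(\frac3d\Big)^{2h}\le\Big(\frac{27k^24^m}{b^2}\Big)^h\le2^{-b^2d^2}$$

for large $b$. There are $|\mathcal V|^{2|\mathcal V|}=2^{O(bd^2)}$ pairs of maps, so this failure probability also tends to zero. ∎

### B. Proof of Lemma 2

Fix a small $\eta>0$. Take a sufficiently long and reliable code with $2\rho-\eta\le R_1+R_2\le2\rho$. The first condition in (7) holds. For the two-way channel, let the announcements be constant. For $\bar\phi$, let them be the inputs of the additional link.

In the second case, Fano's inequality gives $\frac1n\sum_tH(Y'_t)\ge\rho-2\eta$. For small $\eta$, the time average of $\Pr\{Y_t'=0\}$ is then at most $2^{1-\rho}$. The same bound holds for $\Pr\{U_{1,t}\ne U_{2,t}\}$. Hence, in both cases,

$$\frac1n\sum_tH(U_{2,t}|U_{1,t})\le\delta:=h_2(2^{1-\rho})+\rho\,2^{1-\rho},$$

where $h_2$ is the binary entropy. The same is true with the terminals exchanged. Applying Fano's inequality again,

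$$R_2\le\frac1nH(Y^nU_1^nU_2^n|M_1)+\eta\le\frac1n\sum_tH(Y_t|K_{1,t})+\delta+\eta.$$

The symmetric inequality gives $R_1\le\rho+\delta+\eta$. Therefore

$$\frac1n\sum_tH(Y_t|K_{1,t})\ge\rho-2\delta-3\eta,$$

and likewise for terminal 2. Since $\rho\ge2b$, we have $2\delta+3\eta\le1/b$ for large $b$ and small $\eta$. ∎

### C. Proof of Lemma 3

*Preliminaries.* If $q(\cdot|w)\ge0$ has total mass at most one for each $w$, then $\mathbf E[q(X|W)/P_{X|W}(X|W)]\le1$. By Markov's inequality, $\imath(X|W)$ exceeds $-\frac1b\log q(X|W)$ by more than $x$ with probability at most $2^{-bx}$. For $X\in\{\alpha,\beta,\zeta\}$ this gives three rules.

* **(R1)** We have $\imath(X|WW')\lesssim\imath(X|W)$. If $W=W'$ w.h.p., then $\imath(X|W)\simeq\imath(X|W')$.
* **(R2)** On an event where $X$ lies in a list of size at most $2^{b(x+o(1))}$ determined by $W$, we have $\imath(X|W)\lesssim x$.
* **(R3)** The variables $\imath(X|W)$ are uniformly integrable. For these and for bounded variables, $\xi\lesssim\xi'$ therefore implies $\mathbf E\xi\le\mathbf E\xi'+o(1)$. If also $\mathbf E\xi\ge\mathbf E\xi'-o(1)$, then $\xi\simeq\xi'$.

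A port output has entropy at most $1+b\Pr\{\text{accepted}\}$. By (7), $\zeta$ is accepted with probability $1-O(1/b)$. The size and the degree of the graph now give, for every $W$,

$$\imath(\alpha|W),\ \imath(\beta|W)\lesssim2,\qquad \imath(\beta|\alpha W),\ \imath(\alpha|\beta W)\lesssim1. \tag{9}$$

Given $W$, at most $2^{bx}$ vertices have $\imath(\alpha|W)\le x$, and at most $2^{by}$ have $\imath(\beta|W)\le y$. Apply (G1) and (R2) to these sets, for $x,y$ in an arbitrarily fine finite grid in $[0,3]$. We obtain

$$\imath(\zeta|W)\lesssim\max\{\imath(\alpha|W),\ \imath(\beta|W),\ \imath(\alpha|W)+\imath(\beta|W)-1\}.$$

By the chain rule for $\imath$, this has two consequences.

* **(R4)** On an event where $\imath(\beta|\alpha W)\gtrsim1$ and $\imath(\alpha|\beta W)\gtrsim1$, we have $\imath(\zeta|W)\gtrsim3$.
* **(R5)** If $\alpha$ and $\beta$ are independent given $W$, then $\min\{\imath(\alpha|W),\imath(\beta|W)\}\simeq0$.

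*Proof of (a).* Let $N$ list all controls, all acceptance indicators, the two labels of each accepted pair, and the two vertices of each rejected pair. Then $H(N)=o(Lb)$.

A terminal can recover the other vertex of an accepted pair from its own vertex, the port output and $N$. So $(K_{i,t},N)$ determines the record of the wire-tapper $(\emptyset,\emptyset)$ up to and including the control of time $t$. By (7) and (8),

$$\sum_tH(Y_t|K_{i,t}N)\ge(2-o(1))Lb.$$

The output $Y_t$ is a function of the control, the presented pairs and the receipts of time $t$. Condition each presented pair and each receipt on $M_i$ and on the preceding record. By the chain rule, these conditional entropies add up to at least $(2-o(1))Lb$.

The receipts contribute at most $Lb$. The pairs contribute at most $(1+o(1))Lb$ by (9), because terminal $i$ knows its own vertex. Both contributions are therefore $(1+o(1))Lb$. Now (9) and (R3) give (a).

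By (R1), it follows that

$$\imath(\beta|\alpha W_{S,\emptyset})\simeq\imath(\alpha|\beta W_{\emptyset,S})\simeq1\quad\text{for every }S. \tag{10}$$

*An entropy balance.* Set $e(S,S')=\mathbf E\,\imath(\zeta|W_{S,S'})$. Expand the entropy of the complete record of the wire-tapper $(S,S')$ by the chain rule, and divide by $Lb$. The presented pairs contribute $e(S,S')$. Denote the contribution of the ticket entries by $g(S,S')$. Every record is a function of the messages, so the total is at most $4+o(1)$ by (7).

For the wire-tapper $(\emptyset,\emptyset)$, (10) and (R4) give $e\ge3-o(1)$, and the proof of (a) gives $g\ge1-o(1)$. Its total is thus $4+o(1)$, and its controls and announcements contribute $o(1)$. For any other wire-tapper the total is no smaller, and the controls and announcements contribute no more. Hence

$$e(S,S')+g(S,S')=4+o(1). \tag{11}$$

Up to $o(1)$, a ticket entry has entropy at most 1, 3 or 4 units, according as it contains no vertex, one vertex or an edge. Therefore

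$$e(S,S')\ge3-2\|S\|-2\|S'\|+\|S\cap S'\|-o(1). \tag{12}$$

*Proof of (b).* The record of the wire-tapper $(S,S^c)$ is equivalent to a conversation in which each symbol is a function of one message and the earlier symbols. This is clear for controls, presented vertices and announcements. For a ticket in $S$, terminal 1 announces $(\theta_1,a_1)$, and terminal 2 then announces the receipt. For a ticket in $S^c$, terminal 2 announces $(\theta_2,a_2)$, and terminal 1 then announces the receipt.

The message pairs consistent with any initial part of such a conversation form a product set. So $M_1$ and $M_2$, and hence $\alpha$ and $\beta$, are independent given $W=W_{S,S^c}$.

By (R5) and (9), $\imath(\zeta|W)\lesssim1$. By (12) and (R3), $\imath(\zeta|W)\simeq1$. Then (11) gives $g(S,S^c)=3+o(1)$.

Deleting a vertex from an entry lowers its entropy by at most $2+o(1)$ units, and less conditioning cannot lower it. Thus $g(S,\emptyset)\ge3-2\|S^c\|-o(1)$. By (11) and symmetry,

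$$e(S,\emptyset)\le3-2\|S\|+o(1),\qquad e(\emptyset,S^c)\le1+2\|S\|+o(1). \tag{13}$$

Let $\chi=\mathbf 1\{\imath(\alpha|W)<\imath(\beta|W)\}$. On $\{\chi=0\}$ we have $\imath(\alpha|\beta W)=\imath(\alpha|W)\simeq1$. On $\{\chi=1\}$ we have $\imath(\beta|\alpha W)\simeq1$. Combining these with (10), (R1) and (R4), we obtain

$$\imath(\zeta|W_{S,\emptyset})\gtrsim3-2\chi,\qquad \imath(\zeta|W_{\emptyset,S^c})\gtrsim1+2\chi.$$

Comparison with (13) shows that $\mathbf E\chi=\|S\|+o(1)$ and that both relations hold with $\simeq$. Subtracting (10) gives

$$\imath(\alpha|W_{S,\emptyset})\simeq2-2\chi,\qquad\imath(\beta|W_{\emptyset,S^c})\simeq2\chi. \tag{14}$$

The variable $W_S^*$ is a function of $W_{S,\emptyset}$, which in turn is a function of $(W_S^*,N)$. By (8), $I(\alpha;N|W_S^*)\le H(N)/L=o(b)$. Hence $\imath(\alpha|W_S^*)\simeq\imath(\alpha|W_{S,\emptyset})$ by (R1) and (R3). It follows that

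$$F(S)=\chi=1-G(S^c)\quad\text{w.h.p.} \tag{15}$$

Relations (14) and (15), applied to $S$ and to $S^c$, prove (b). They also give $\mathbf EG(S)=\|S\|+o(1)$.

*Proof of (c).* By (b), (9) and (R1), $\imath(\zeta|W_{S,S})$ is asymptotically at most 0, 1 or 3, according as both, one or neither of $F(S),G(S)$ equals one. That is,

$$\imath(\zeta|W_{S,S})\lesssim3-\tfrac32\big(F(S)+G(S)\big)-\tfrac12|F(S)-G(S)|.$$

By (12), the mean of the left side is at least $3-3\|S\|-o(1)$. So $F(S)=G(S)$ w.h.p. Together with (15), this proves (c).

*Proof of (d).* By (b), $F(\mathcal J)=1$ w.h.p., and so $\imath(\alpha|W_{\mathcal J,S})\simeq0$. With (b) and (9), this gives

$$\imath(\zeta|W_{\mathcal J,S})\simeq\imath(\beta|\alpha W_{\mathcal J,S})\lesssim1-G(S).$$

By (12), $e(\mathcal J,S)\ge1-\|S\|-o(1)$. Now (R3) and (c) give the first relation in (d). The second is symmetric. ∎

### D. Proof of Lemma 4

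Lemma 3 holds for every sequence of sets, and hence uniformly in $S$. Its conclusions thus remain true when the quantities defined for fixed $S$ are evaluated at a random set independent of $(M_1,M_2,\tau)$.

*Selection of one ticket.* By Lemma 3(b) and (R1), $S\subseteq S'$ implies $F(S)\le F(S')$ w.h.p. By Lemma 3(c), two disjoint sets therefore w.h.p. do not both have $F=1$.

Color the elements of $\mathcal J$ independently and uniformly with colors $v=(v_1,v_2,v_3)\in\mathbb F_2^3$. The means of $F$ on the eight color classes add up to $1+o(1)$. So w.h.p. exactly one class, of color $v^*$ say, has $F=1$.

For $\psi:\mathbb F_2^3\to\{0,1\}$, let $S_\psi$ be the set of elements whose color has $\psi=1$. Monotonicity and Lemma 3(c) show that w.h.p.

$$F(S_\psi)=\psi(v^*)\quad\text{for every }\psi. \tag{16}$$

By Markov's inequality, w.h.p. the outcome $(M_1,M_2,\tau)$ is such that (16) holds for a fraction $1-o(1)$ of the colorings. Fix such an outcome. By symmetry among the colors, $v^*$ is uniformly distributed over these colorings.

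Expand $f(S)=(-1)^{F(S)}$ as $\sum_I\hat f(I)(-1)^{|I\cap S|}$. Using $\psi=v_1$, $v_2$ and $v_1+v_2$ in (16), we get

$$\sum_I\hat f(I)^3=\mathbf E\big[f(S_{v_1})f(S_{v_2})f(S_{v_1+v_2})\big]=1-o(1).$$

Since $\sum_I\hat f(I)^2=1$, some $I_0$ has $\hat f(I_0)=1-o(1)$. Using $\psi=v_1$ and $v_1+v_2v_3$, we get

$$\sum_I2^{-|I|}\hat f(I)^2=\mathbf E\big[f(S_{v_1})f(S_{v_1+v_2v_3})\big]=\tfrac12+o(1).$$

Hence $|I_0|=1$.

Let $R$ be a uniformly random subset of $\mathcal J$, independent of everything else. Define $J=J_\tau$ as the first index $j$ that minimizes $\Pr_R\{F(R)\ne\mathbf 1\{j\in R\}\}$. We have shown that $F(R)=\mathbf 1\{J\in R\}$ w.h.p. The index $J$ is a function of $(\alpha,W_{\mathcal J}^*)$. For $\tau=(t,\kappa)$ it is therefore a function of $Q_t$.

Define $J'$ from $G$ in the same way. It is a function of $(\beta,W_{\emptyset,\mathcal J})$. The indicators of two different indices disagree for half of all sets $R$. So Lemma 3(c) gives $J=J'$ w.h.p.

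*The presented pair is that ticket.* Set $R^+=R\cup\{J\}$ and $R^-=R\setminus\{J\}$. Given $(M_1,M_2,\tau)$, the law of each of these sets is at most twice the uniform law. Thus every statement that holds w.h.p. at $S=R$ also holds w.h.p. at $S=R^\pm$. In particular, w.h.p. $F(R^+)=G(R^+)=1$ and $F(R^-)=0$. Let

$$W=(J,R^-,W_{R^-,R^-}).$$

Fix $\varepsilon>0$ and apply Lemma 3(b) at $S=R^+$. W.h.p., $\alpha$ lies in a list of at most $2^{\varepsilon b}$ vertices determined by $(W,A_J)$, and $\beta$ lies in such a list determined by $(W,B_J)$. For each value of $W$, enumerating these lists gives at most $2^{2\varepsilon b}$ pairs of maps $(f,g)$, and w.h.p. $\zeta=(f(A_J),g(B_J))$ for one of them. Since $\varepsilon$ is arbitrary, (G2) and (R2) yield

$$\imath(\zeta|W)\lesssim2\quad\text{on the event }\{\zeta\ne(A_J,B_J)\}. \tag{17}$$

Next let $\widetilde W=(\alpha,R^-,W_{\mathcal J,R^-})$. For fixed $S$, the event $\{R^-=S\}$ depends only on $(\alpha,W_{\mathcal J,\emptyset})$ and the independent set $R$. So $\imath(\beta|\widetilde W)$ equals $\imath(\beta|\alpha W_{\mathcal J,S})$ evaluated at $S=R^-$. By Lemma 3(d), $\imath(\beta|\widetilde W)\simeq1$. Since $(\alpha,W)$ is a function of $\widetilde W$, we get $\imath(\beta|\alpha W)\gtrsim1$.

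The symmetric argument with $J'$ in place of $J$, together with $J=J'$ w.h.p. and (R1), gives $\imath(\alpha|\beta W)\gtrsim1$. By (R4), $\imath(\zeta|W)\gtrsim3$. Comparing this with (17), we conclude that $\tau$ is regular w.h.p.

*Tickets are rarely repeated.* Let $\Xi_0$ be the set of regular indices. Since $H(\Xi_0)\le L$, Lemma 3(a), (8) and (R3) give

$$\imath(\beta|M_1W_{\emptyset,\emptyset}\Xi_0)\simeq1.$$

All indices $J_j$ with $j\le\tau$ are functions of $(M_1,W_{\emptyset,\emptyset})$. Suppose that $\tau$ is regular and that $J_\tau=J_j$ for a regular $j<\tau$. Then $\beta$ equals the second vertex presented at the first such $j$, and this vertex is determined by $(M_1,W_{\emptyset,\emptyset},\Xi_0)$. By (R2), the equivocation above is $\simeq0$ on this event. Hence the probability of the event tends to zero. ∎
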